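# The Bochner–Riesz problem for the Hermite operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all pairs $(p,\alpha)$ for which the Bochner–Riesz means of the Hermite operator are uniformly bounded on $L^p(\mathbb R^2)$, endpoints included. In every higher dimension we extend Karadzhov's sharp range of 1994. Given the recently announced restriction theorem for the paraboloid, our method also determines the critical index for all $p$ in dimensions three and four. Finally, we prove Schippa's prediction that for $d\ge3$ even the localized means are worse than the Euclidean ones.

## 1. Introduction

Let $H=-\Delta+|x|^2$ on $\mathbb R^d$, $d\ge 2$, and let $S_\lambda^\alpha=(1-H/\lambda)_+^\alpha$ for $\alpha\ge0$. The Hermite Bochner–Riesz problem asks when
$$\sup_{\lambda>0}\|S^\alpha_\lambda\|_{L^p\to L^p}<\infty. \tag{1}$$
For $p<\infty$ this is equivalent to $S^\alpha_\lambda f\to f$ in $L^p$ for all $f\in L^p$. By duality it suffices to consider $2<p\le\infty$. Put
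$$\vartheta=\frac12-\frac1p,\qquad \delta(p)=\max\Big(d\vartheta-\frac12,\,0\Big),\qquad \gamma(p)=\frac13\Big(d\vartheta-\frac1p\Big),$$
$$q_d=\frac{2(d+1)}d,\qquad p_d=\begin{cases}2\,\dfrac{3d+2}{3d-2},& d\text{ even},\\[2mm] 2\,\dfrac{3d+1}{3d-3},& d\text{ odd}.\end{cases}$$
Here $\delta$ is the Euclidean index, and $p_2=4$, $p_3=10/3$, $p_4=14/5$.

### Previous results

Lee and Ryu [LR, §4] proved that (1) requires
$$\alpha>\delta(p)\quad\text{and}\quad\alpha\ge\gamma(p). \tag{2}$$
One has $\gamma(p)>\delta(p)$ exactly when $q_d<p<2\frac{2d-1}{2d-3}$. They asked whether (1) holds up to this lower bound, and described the question as seemingly beyond reach.

Sufficiency of (2) was known for $p\ge 2d/(d-2)$, by Karadzhov [K]. In the plane this is only $p=\infty$. Larger ranges were known for localized means. Thangavelu [T2] treated output in a fixed compact set for $p\ge 2\frac{d+1}{d-1}$. Lee and Ryu reached $p>p_d$ after cutting the kernel off from its caustics and from the sphere $|x|^2=\lambda$.

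Schippa [Sc] proposed $q_d$ as the critical exponent, on the basis of local smoothing for the Hermite wave equation. He also found that the Lee–Ryu phase violates Bourgain's condition, and predicted that the localized means do not have the Euclidean index.

### New results

**Theorem 1.** *Let $d=2$ and $2<p\le\infty$. Then (1) holds if and only if (2) holds, that is,*
$$\alpha>0\ \ (2<p\le3),\qquad \alpha\ge\frac13-\frac1p\ \ (3<p<6),\qquad \alpha>\frac12-\frac2p\ \ (6\le p\le\infty).$$

**Theorem 2.** *Let $d\ge3$ and $p_d\le p\le\infty$. Then (1) holds if and only if $\alpha>\delta(p)$.*

For $d=3,4$ we have $p_d=2\frac{2d-1}{2d-3}$, so by (2) the threshold in Theorem 2 cannot be lowered.

For $g$ supported in $[0,1]^n$, let $\mathcal Eg(u,v)=\int e^{i(u\cdot y+v|y|^2)}g(y)\,dy$. Consider the statement
$$\|\mathcal Eg\|_{L^{q_n}(\mathbb R^n\times[0,\Theta])}\le C_\varepsilon\Theta^\varepsilon\|g\|_{q_n}\qquad(\Theta\ge1,\ \varepsilon>0). \tag{R$_n$}$$
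It follows from Stein's restriction conjecture for the paraboloid by interpolation with the trivial $L^2$ bound. It is classical for $n=1$ [Z]. A proof of the restriction conjecture in all dimensions was recently released [O]. I have not verified that manuscript, so I keep $(\mathrm R_d)$ as an explicit hypothesis in the only theorem that uses it.

**Theorem 3.** *Assume $(\mathrm R_d)$. Then (1) holds for $2<p\le q_d$ and every $\alpha>0$. If $d=3$ or $d=4$, then (1) holds for all $2<p\le\infty$ and all $\alpha>\max(\delta(p),\gamma(p))$.*

The first assertion is the easy part. Interpolating it with Karadzhov's theorem gives no sharp result at any intermediate exponent.

**Theorem 4.** *Let $d\ge3$, let $2<p<\infty$, and let $\mathcal O$ be a nonempty open subset of the unit ball. If*
$$\sup_\lambda\|1_{\sqrt\lambda\mathcal O}\,S^\alpha_\lambda\,1_{\sqrt\lambda\mathcal O}\|_{p\to p}<\infty,$$
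*then $\alpha\ge\gamma(p)/4$. In particular $\alpha\ge 1/(24d)$ at $p=2d/(d-1)$, where the Euclidean index is $0$.*

Theorems 1, 2 and 4 are unconditional. Given $(\mathrm R_d)$, only the range $q_d<p<p_d$ is not fully settled. There we leave open the endpoint $\alpha=\gamma(p)$ for $d=3,4$, and the critical index for $d\ge5$.

### Method

The main new idea removes the caustics without analysing them. The oscillator is a sum of $d$ commuting one-dimensional oscillators, and we let each run for its own extra time. This factors each piece of $S^\alpha_\lambda$ into an almost Euclidean operator without caustics and a tensor product of one-dimensional propagators. After averaging over the extra times, the tensor product is controlled by the planar restriction theorem. This works in every dimension because $p_d\le4$.

We apply this on dyadic layers around $|x|^2=\lambda$, as in Koch and Tataru [KT]. All $\varepsilon$-losses are powers of a parameter $N$ attached to the layer, and $N\sim1$ on the layer responsible for $\gamma(p)$. This gives the endpoint in Theorem 1.

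## 2. Tools

Write $D=-i\nabla$, $R=\sqrt\lambda$, and
$$U(t)=e^{-itH/2},\qquad V(t)=e^{it\lambda/2}U(t),\qquad \mathbf U(t_1,\dots,t_d)=\prod_j e^{-it_j(D_j^2+x_j^2)/2}.$$
We assume $\lambda\ge d$, since otherwise $S^\alpha_\lambda=0$. Estimates are proved for Schwartz functions and extend to $L^2\cap L^p$ by approximation. A *cutoff* is a smooth function supported in $[-1,1]$, each of whose derivatives is bounded uniformly in the parameters under discussion.

In one dimension and for $0<|t|<\pi$, Mehler's formula gives the kernel of $U(t)$ as
$$c_{\operatorname{sgn}t}\,|\sin t|^{-1/2}\exp i\Big(\frac{(x-y)^2}{2\sin t}-\frac{x^2+y^2}2\tan\frac t2\Big). \tag{3}$$
Moreover,
$$U(-t)\,x\,U(t)=x\cos t+D\sin t,\qquad U(-t)\,D\,U(t)=D\cos t-x\sin t, \tag{4}$$
and $U(\pi)$ is a unimodular multiple of the reflection $f\mapsto f(-\cdot)$. The normalized Hermite functions are uniformly bounded and satisfy [T1, Lemma 1.5.1]
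$$|h_n(x)|\lesssim (n+1)^{-1/4}\ \ \big(x^2\le n+\tfrac12\big),\qquad |h_n(x)|\lesssim e^{-cx^2}\ \ (x^2\ge 4n+2). \tag{5}$$

**Theorem A** (Carleson–Sjölin [CS] and Hörmander [H] for $d=2$; Guth–Hickman–Iliopoulou [GHI, Theorem 1.2] in general). *Let $A\in C_c^\infty(\mathbb R^d\times\mathbb R^{d-1})$ and let $\varphi$ be smooth and real. Suppose that near $\operatorname{supp}A$ each map $Y'\mapsto\nabla_X\varphi(X,Y')$ is an immersion with definite second fundamental form. Then for $N\gtrsim1$,*
$$\Big\|\int e^{iN\varphi(X,Y')}A(X,Y')g(Y')\,dY'\Big\|_{p_d}\lesssim_\varepsilon N^{-d/p_d+\varepsilon}\|g\|_{p_d}.$$
*The constant is uniform for $A$ in a bounded subset of $C_c^\infty$ and $\varphi$ in a smooth family of such phases with compact parameter set.*

For the uniformity see [GHI, §§1.2 and 4], where the bounds are uniform over all phases in reduced form.

## 3. Reduction to an estimate on one layer

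Let $\Omega=\{|x|^2\le2d\lambda\}$. The kernel of $S^\alpha_\lambda$ is a sum of $O(\lambda^d)$ terms $c_\mu h_\mu(x)h_\mu(y)$, where $|c_\mu|\le1$, $h_\mu=h_{\mu_1}\otimes\dots\otimes h_{\mu_d}$ and $2|\mu|+d\le\lambda$. By (5), all Lebesgue norms of $h_\mu$ are $O(\lambda^{d/2})$, and $|h_\mu(x)|\lesssim e^{-c|x|^2}$ off $\Omega$. Hence
$$\|1_{\Omega^c}S^\alpha_\lambda\|_{p\to p}\lesssim1,\qquad \|S^\alpha_\lambda\|_{p\to p}\lesssim\lambda^{2d}. \tag{6}$$

Let $\alpha>0$, and take $\eta\in C_c^\infty(\mathbb R)$ equal to $1$ on $[0,1]$. Then $u_+^\alpha\eta(u)=\int c(t)e^{itu/2}dt$ with $|c^{(m)}(t)|\lesssim(1+|t|)^{-1-\alpha-m}$. Substitute $u=1-H/\lambda$ and decompose $c$ dyadically. This gives
$$S^\alpha_\lambda=\sum_{\rho=2^j/\lambda,\ j\ge0}(\lambda\rho)^{-\alpha}\,T_\rho,\qquad T_\rho=\frac1\rho\int\beta(t/\rho)V(t)\,dt, \tag{7}$$
where $\beta$ is a cutoff depending on $j$. From now on $T_\rho$ denotes any operator of this form.

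Fix $1/\lambda\le\rho\le2$. Let $k_0=\max(\rho^{-1/2},R^{1/3})$, and for $k=2^jk_0$ define the layers
$$\Omega_{k_0}=\{x\in\Omega:|\lambda-|x|^2|\le k_0^2\},\qquad \Omega_k=\{x\in\Omega:k^2/4<|\lambda-|x|^2|\le k^2\}\quad(j\ge1).$$
Only $1\le k\lesssim R$ occur. The number $k$ is the local frequency on $\Omega_k$. The corresponding time scale, length scale and oscillation parameter are
$$\tau=\kappa\min(\rho,k/R),\qquad \ell=k\tau,\qquad N=k^2\tau .$$
Here $\kappa\le1/10$ is a small constant depending only on $d$, fixed in Lemma 9. Note that $N=\kappa$ for $k=k_0$, and that $N$ grows by a factor of at least $4$ when $k$ doubles.

Call a pair $(p,\nu)$, with $2\le p\le\infty$ and $\nu\ge0$, *good* if for every $\varepsilon>0$
$$\|1_{\Omega_k}T_\rho\|_{p\to p}\lesssim_\varepsilon N^{\nu+\varepsilon}(\rho/\tau)^{3\gamma(p)} \tag{8}$$
uniformly in $\lambda$, $\rho$ and $k$.

**Proposition 5.** *The pairs $(2,0)$, $(p_d,\delta(p_d))$ and $(\infty,\frac{d-1}2)$ are good. If $(\mathrm R_d)$ holds, so is $(q_d,0)$.*

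**Proof of Theorems 1–3, given Proposition 5.** Necessity is (2). For sufficiency we first show that (1) holds whenever $(p,\nu)$ is good, $\alpha>\nu$ and $\alpha\ge\gamma(p)$.

Fix $\nu<\nu'<\alpha$. The layers with $k\ge\rho R$ have $\tau=\kappa\rho$ and $N\lesssim\lambda\rho$. By (8) they contribute $O((\lambda\rho)^{\nu'})$ in total. On the remaining layers $\tau^3=\kappa^2N/\lambda$, so
$$N^{\nu'}(\rho/\tau)^{3\gamma(p)}\le N^{\nu'}(\rho/\tau)^{3\alpha}\lesssim N^{\nu'-\alpha}(\lambda\rho^3)^\alpha .$$
Summing this geometric series, we obtain
$$\|1_\Omega T_\rho\|_{p\to p}\lesssim(\lambda\rho)^{\nu'}+(\lambda\rho^3)^\alpha\qquad(1/\lambda\le\rho\le2).$$

For $\rho>2$, insert a partition of unity $\sum_m\zeta(t-\pi m)=1$ with $\zeta\in C_c^\infty(-2,2)$. This writes $T_\rho$ as $2/\rho$ times a sum of $O(\rho)$ operators $T_2V(\pi m)$. Each $V(\pi m)$ is an isometry of $L^p$, so $\|1_\Omega T_\rho\|_{p\to p}\lesssim\lambda^\alpha$. Now (6) and (7) give
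$$\|S^\alpha_\lambda\|_{p\to p}\lesssim1+\sum_{\rho\le2}\big((\lambda\rho)^{\nu'-\alpha}+\rho^{2\alpha}\big)+\sum_{\rho>2}\rho^{-\alpha}\lesssim1 .$$

Since $\gamma$ is affine in $1/p$, the Riesz–Thorin theorem shows that good pairs form a convex set in the coordinates $(1/p,\nu)$. Thus $(p,\delta(p))$ is good for $p\ge p_d$, and for all $p\ge2$ when $d=2$. This proves Theorem 1. It also proves Theorem 2, because $\gamma(p)\le\delta(p)$ when $d\ge3$ and $p\ge p_d$.

Under $(\mathrm R_d)$, the pair $(p,0)$ is good for $2\le p\le q_d$, where $\gamma(p)\le0$. For $d=3,4$ we have $\gamma(q_d)=0$ and $\gamma(p_d)=\delta(p_d)$. So $(p,\gamma(p))$ is good for $q_d\le p\le p_d$, which proves Theorem 3. ∎

## 4. Proof of Proposition 5

### 4.1 Local coordinates

Cover $\Omega_k$ by balls $B$ of radius $\ell$ whose centres $x_B$ form a maximal $\ell$-separated subset of $\Omega_k$. For each ball put
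$$X=\frac{x-x_B}\ell,\qquad P=\frac Dk=\frac{D_X}N,\qquad E=\frac{\lambda-|x_B|^2}{k^2},\qquad b=\frac{\tau x_B}k .$$
Then
$$|E|\le1,\qquad |E|\ge\tfrac14\ \text{ unless }N=\kappa,\qquad \tau+|b|\le C_d\kappa. \tag{9}$$

Call an operator *admissible* if it is a polynomial in $X$ and $P$ of bounded degree with bounded coefficients. The order of the factors is immaterial, since $[X_j,P_j]=i/N$ and $N\ge\kappa$. By (4), the conjugation $Q\mapsto\mathbf U(-\tau a)Q\,\mathbf U(\tau a)$ acts by
$$X_j\mapsto X_j\cos\tau a_j+P_j\frac{\sin\tau a_j}\tau+b_j\frac{\cos\tau a_j-1}{\tau^2},$$
$$P_j\mapsto P_j\cos\tau a_j-X_j\,\tau\sin\tau a_j-b_j\frac{\sin\tau a_j}\tau .$$
So for $a\in[-4,4]^d$ it preserves admissibility, and the new coefficients have uniformly bounded derivatives in $a$.

We localize in phase space with weights whose inverses are admissible. Let
$$w(z)=\prod_j(1+z_j^2)^{-1},\qquad \Lambda_B=w(X)\,w(P),$$
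so that $\Lambda_B^{-1}$ is admissible. For $|t|\le\rho+\tau$ let
$$\sigma=|t|+\tau\lesssim\rho,\qquad W(x)=w\Big(\frac{x-x_B\cos t}{k\sigma}\Big).$$
By (4),
$$U(t)\,\frac{x-x_B\cos t}{k\sigma}\,U(-t)=\frac{\tau\cos t}\sigma X-\frac{\sin t}\sigma P .$$
Hence $U(t)W^{-1}U(-t)$ is admissible too.

### 4.2 Almost orthogonality

**Lemma 6.** *Let $f_{B,t}=U(-t)\Lambda_BU(t)f$. For $2\le p\le\infty$, with the usual modification at $p=\infty$,*
$$\Big(\int_{|t|\le\rho+\tau}\sum_B\|f_{B,t}\|_p^p\,dt\Big)^{1/p}\lesssim\tau^{1/p}\|f\|_p .$$

*Proof.* The function $w$ is the Fourier transform of a probability measure. So $\Lambda_B$ is an average of products of translations, modulations and unimodular constants. By (4), so is $U(-t)\Lambda_BU(t)$. This proves the case $p=\infty$, and by interpolation it remains to treat $p=2$.

Write $X_B=(x-x_B)/\ell$. These points are $1$-separated, so
$$\sum_Bw(X_B)^2(1+|X_B|)\lesssim1.$$
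In particular the integral in the lemma is $O(\rho\|f\|_2^2)$. It therefore suffices to prove the bound $O((k/R)\|f\|_2^2)$, and we may assume $k<R/2$.

Then $R/2\le|x_B|\le|x|+\ell|X_B|$, and hence $\sum_Bw(X_B)^2\lesssim(|x|+\ell)/R$. Since $\ell\le k$, it is enough to show that for each $j$
$$\int_{-\pi}^{\pi}\int|x_j|\,|w(D/k)U(t)f|^2\,dx\,dt\lesssim k\|f\|_2^2 .$$
The factors acting in the other variables are contractions on $L^2$ and can be dropped. Expanding in the functions $h_n(x_j)$ and using orthogonality in $t$, we are reduced to the one-dimensional bound
$$\int|x|\,|w(D/k)h_n|^2dx\lesssim k. \tag{10}$$

Put $a_n=\|w(D/k)h_n\|_2=\|w(\cdot/k)h_n\|_2$ and $a_{-1}=0$. We use (5) for $\xi^2\le n+\frac12$, and $w(\xi/k)^2\le k/|\xi|$ elsewhere. This gives $a_n^2\lesssim k(n+1)^{-1/2}$. Since $|w'|\le w$ and $xh_n=\sqrt{n/2}\,h_{n-1}+\sqrt{(n+1)/2}\,h_{n+1}$, we also get
$$\|x\,w(D/k)h_n\|_2\le\sqrt{n+1}\,(a_{n-1}+a_{n+1})+a_n/k\lesssim k^{1/2}(n+1)^{1/4}.$$
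Now (10) follows from the Cauchy–Schwarz inequality. ∎

### 4.3 Averaging in time

The next lemma is a localized form of the link between restriction and Schrödinger smoothing found by Rogers [R]. In it $U$ acts on $\mathbb R^n$, and $W=w((\cdot-y_0)/(k\sigma))$ with arbitrary $y_0\in\mathbb R^n$.

**Lemma 7.** *Assume $(\mathrm R_n)$. For $2\le p\le q_n$ and $|t|\le\rho+\tau$,*
$$\Big(\int_{-4}^4\|U(t+\tau s)(Wg)\|_p^p\,ds\Big)^{1/p}\lesssim_\varepsilon N^\varepsilon(\sigma/\tau)^{n\vartheta}\|g\|_p .$$

*Proof.* The case $p=2$ is trivial, so by interpolation we take $p=q_n$. Then $n\vartheta=1/p$. Tile $\mathbb R^n$ by cubes of side $r=k\sigma$. The suprema of $W$ over these cubes have bounded sum. So we may replace $Wg$ by a function $G$ supported in a single cube $y_1+[0,r]^n$.

All times $t'=t+\tau s$ satisfy $|t'|\le3$, so $|\sin t'|\sim|t'|$. With $\tilde G(Y)=G(y_1+rY)$, formula (3) gives
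$$|U(t')G(x)|=c\,r^n|\sin t'|^{-n/2}\,\Big|\mathcal E\tilde G\Big(r\,\frac{y_1\cos t'-x}{\sin t'},\ \frac{r^2\cot t'}2\Big)\Big| .$$
Let $J$ be an interval on which $|t'|\sim\sigma'$. Take the two arguments of $\mathcal E\tilde G$ as new variables $(u,v)$. Then $dx\,dt'\sim(\sigma'/r)^{n+2}du\,dv$, and $v$ ranges over an interval of length $O(r^2|J|/\sigma'^2)$. A translation in $v$ only multiplies $\tilde G$ by a unimodular function. Since $np=2n+2$, the estimate $(\mathrm R_n)$ gives
$$\int_J\|U(t')G\|_p^p\,dt'\lesssim\sigma'\big(1+r^2|J|/\sigma'^2\big)^\varepsilon\|G\|_p^p .$$

If $|t|\ge8\tau$, take $J=[t-4\tau,t+4\tau]$ and $\sigma'=\sigma$. The right side is then $O(\sigma N^\varepsilon\|G\|_p^p)$. If $|t|<8\tau$, then $\sigma\sim\tau$, and we sum over dyadic $\sigma'\lesssim\tau$ using
$$\sum_{\sigma'}\sigma'(1+N\tau/\sigma')^\varepsilon\lesssim\tau N^\varepsilon\qquad(\varepsilon<1).$$
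In both cases, dividing by $\tau$ gives the claim. ∎

### 4.4 Two local estimates

In this subsection $Q$ is admissible and
$$M=\int\chi(s)V(\tau s)\,ds \tag{11}$$
for some cutoff $\chi$.

**Lemma 8.** *For $1<p<\infty$,*
$$\|MQv\|_{L^p(B)}\lesssim\int_{-1}^1\|U(\tau s)v\|_p\,ds.$$

*Proof.* Commute $Q$ to the left using §4.1. This writes $MQv$ as a bounded number of terms $X^\mu P^{\mu'}u$, where $u=M'v$ and $M'$ is of the form (11). Let
$$\mathcal P=k^{-2}(H-\lambda)=|P|^2-E+2b\cdot X+\tau^2|X|^2 .$$
Since $V(\tau s)=e^{-isN\mathcal P/2}$ and $N\ge\kappa$, integration by parts in $s$ gives
$$\|\mathcal P^mu\|_p\lesssim_m\int_{-1}^1\|U(\tau s)v\|_p\,ds\qquad(m\ge0).$$

In the variable $Z=NX$ we have $P=D_Z$ and $B=\{|Z|\le N\}$. The operator $\mathcal P$ is $-\Delta_Z$ plus a potential that is uniformly bounded, with all its derivatives, on $|Z|\le N+2$. Interior elliptic estimates on unit balls therefore give
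$$\|P^{\mu'}u\|_{L^p(B)}\lesssim\sum_{m\le|\mu'|}\|\mathcal P^mu\|_p.$$
As $|X|\le1$ on $B$, the lemma follows. ∎

**Lemma 9.** *If $\kappa$ is small enough, then uniformly in $a\in[3,3+\kappa]^d$,*
$$\|M\mathbf U(\tau a)Qv\|_{L^{p_d}(B)}\lesssim_\varepsilon N^{\delta(p_d)+\varepsilon}\|v\|_{p_d},$$
$$\|M\mathbf U(\tau a)Qv\|_{L^\infty(B)}\lesssim N^{\frac{d-1}2}\ell^{-\frac d2}\|v\|_2 .$$

*Proof.* **The kernel.** Apply (3) in the $j$-th variable at time $\tau s_j$, where $s_j=s+a_j$. Substitute $x=x_B+\ell X$ and $y=x_B+\ell Y$. Up to a unimodular constant, the kernel of $M\mathbf U(\tau a)Q$ with respect to $dY$ is
$$K(X,Y)=N^{d/2}\int e^{iN\Phi(s,X,Y)}A(s,X,Y)\,ds,$$
where
$$\begin{aligned}\Phi=\frac{Es}2+\sum_j\Big[&\frac{\tau(X_j-Y_j)^2}{2\sin\tau s_j}-\frac{\tan(\tau s_j/2)}\tau\Big(b_j(X_j+Y_j)+\frac{\tau^2}2(X_j^2+Y_j^2)\Big)\\&-b_j^2\,\frac{\tan(\tau s_j/2)-\tau s_j/2}{\tau^3}\Big].\end{aligned}$$
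Here $Q$ has been transposed onto the kernel. The amplitude $A$ is therefore a polynomial in $(X,Y)$ of bounded degree whose coefficients are cutoffs in $s$.

The phase $\Phi$ is quadratic in $(X,Y)$. Its coefficients are smooth in $(s,E,b,\tau,a)$, including at $\tau=0$. For $b=0$, $\tau=0$ and $a=(3,\dots,3)$ it equals
$$\Phi_0=\frac{Es}2+\frac{|X-Y|^2}{2(s+3)} .$$
By (9), for $|X|\le2$ and $|s|\le1$,
$$\partial_s\Phi=\frac12\Big(E-\frac{|X-Y|^2}{(s+3)^2}\Big)+O_d\big(\kappa(1+|Y|^2)\big),\qquad|\partial_s^m\Phi|\lesssim_m1+|Y|^2 .$$

**The nonstationary region.** For small $\kappa$ we have $|\partial_s\Phi|\gtrsim1+|Y|^2$ in each of the following cases:

- $|X-Y|\ge5$;
- $E\le-\frac14$;
- $E\ge\frac14$ and $|X-Y|\le\frac12$.

There, integration by parts gives $|K|\lesssim_m N^{-m}(1+|Y|)^{-m}$ for every $m$, which is acceptable for both estimates. If $N=\kappa$, the rest of the kernel is bounded and compactly supported, and we are done.

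**The stationary region.** It remains to treat $\frac14\le E\le1$, with $K$ smoothly truncated to $|X|\le2$ and $\frac14\le|X-Y|\le6$. On the interval $\frac18\le s+3\le13$ we have $\partial_s^2\Phi_0\gtrsim1$, and $\Phi_0$ has the single critical point $s+3=|X-Y|/\sqrt E\in[\frac14,12]$. For small $\kappa$, the phase $\Phi$ likewise has a single, uniformly nondegenerate critical point on this interval. By stationary phase, the truncated kernel equals
$$N^{\frac{d-1}2}e^{iN\Psi(X,Y)}A_N(X,Y),$$
with $A_N$ in a bounded subset of $C_c^\infty$. The second estimate now follows from the Cauchy–Schwarz inequality.

The critical value $\Psi$ depends smoothly on $(X,Y,E,b,\tau,a)$. For $b=0$, $\tau=0$ and $a=(3,\dots,3)$ it is $\sqrt E\,|X-Y|-3E/2$. Use a finite partition of unity so that one coordinate of $X-Y$, say the last, stays away from $0$, and freeze $Y_d$. Then $Y'\mapsto\nabla_X|X-Y|$ is an immersion into the unit sphere, so the hypothesis of Theorem A holds for the unperturbed phase. That hypothesis is open in $C^3$, so it holds for our whole compact family of phases once $\kappa$ is small. Theorem A and Minkowski's inequality in $Y_d$ give the bound $N^{\frac{d-1}2-\frac d{p_d}+\varepsilon}=N^{\delta(p_d)+\varepsilon}$. ∎

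### 4.5 Removing the caustics

**Lemma 10.** *Let $(p,\nu)$ be one of the pairs in Proposition 5, with $(\mathrm R_d)$ assumed for the last one. For $M$ as in (11) and $|t|\le\rho+\tau$,*
$$\|M\Lambda_B^{-1}U(t)g\|_{L^p(B)}\lesssim_\varepsilon N^{\nu+\varepsilon}(\rho/\tau)^{d\vartheta}\|g\|_p .$$

*Proof.* By §4.1, the operators
$$Q=\Lambda_B^{-1}U(t)W^{-1}U(-t),\qquad Q_a=\mathbf U(-\tau a)\,Q\,\mathbf U(\tau a)$$
are admissible. For every $a\in[3,3+\kappa]^d$,
$$M\Lambda_B^{-1}U(t)g=MQ\,U(t)(Wg)=M\mathbf U(\tau a)Q_a\,v_a, \tag{12}$$
where $v_a=\mathbf U(t-\tau a_1,\dots,t-\tau a_d)(Wg)$.

*The case $p=p_d$.* Apply Lemma 9 to the last expression in (12). The left side does not depend on $a$, so we may average over $a$:
$$\|M\Lambda_B^{-1}U(t)g\|_{L^p(B)}\lesssim N^{\delta(p)+\varepsilon}\Big(\int_{[3,3+\kappa]^d}\|v_a\|_p^p\,da\Big)^{1/p}.$$
The map $g\mapsto v_a(x)$ is a tensor product of $d$ one-dimensional operators. The $j$-th of them takes functions of $x_j$ to functions of $(a_j,x_j)$. Since $p_d\le4=q_1$ and $(\mathrm R_1)$ is true, Lemma 7 bounds each of them on $L^p$ by $C_\varepsilon N^\varepsilon(\sigma/\tau)^\vartheta$. By Fubini's theorem these bounds multiply. As $\sigma\lesssim\rho$, the claim follows.

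*The case $p=\infty$.* Use the second estimate of Lemma 9 for any fixed $a$, together with
$$\|v_a\|_2=\|Wg\|_2\lesssim(k\sigma)^{d/2}\|g\|_\infty,\qquad k\sigma/\ell=\sigma/\tau.$$

*The cases $p=2$ and $p=q_d$.* Apply Lemma 8 to the middle expression in (12). Then use unitarity if $p=2$, and Lemma 7 with $n=d$ if $p=q_d$. ∎

### 4.6 Summation

Fix a cutoff $\zeta$ with $\int\zeta=1$. Then
$$T_\rho=\frac1\rho\int_{|t|\le\rho+\tau}M_tV(t)\,dt,\qquad M_t=\int\zeta(s)\,\beta\Big(\frac{t+\tau s}\rho\Big)V(\tau s)\,ds .$$
Each $M_t$ has the form (11), because $\tau\le\rho$. For every ball we have $U(t)f=\Lambda_B^{-1}U(t)f_{B,t}$. By Lemma 10, Hölder's inequality and Lemma 6,
$$\begin{aligned}\|T_\rho f\|_{L^p(\Omega_k)}&\lesssim N^{\nu+\varepsilon}\Big(\frac\rho\tau\Big)^{d\vartheta}\,\frac1\rho\int_{|t|\le\rho+\tau}\Big(\sum_B\|f_{B,t}\|_p^p\Big)^{1/p}dt\\&\lesssim N^{\nu+\varepsilon}\Big(\frac\rho\tau\Big)^{d\vartheta-1/p}\|f\|_p .\end{aligned}$$
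Since $d\vartheta-1/p=3\gamma(p)$, this is (8). Proposition 5 is proved, and with it Theorems 1–3. ∎

## 5. Proof of Theorem 4

We use Fefferman's randomization argument [F] with a compressed family of classical orbits, in the spirit of Bourgain [B] and Sogge [So].

After a rotation, $\mathcal O$ contains a ball $B(y,2\eta)$ with $y=y_1e_1$ and $0<y_1<1$. Let $\lambda=2n+d$ be a large eigenvalue, let $\Pi$ be the projection onto its eigenspace, and put $F=B(Ry,\eta R)$.

**Step 1: passing to the projection.** Choose $\zeta\in C_c^\infty(0,\infty)$ with $\sum_m\zeta(t+2\pi m)=1/(2\pi)$, and let $\phi(u)=\int\zeta(t)e^{itu/2}dt$. Then $\Pi=\phi(\lambda-H)$. The Fourier transform of $u_+^\alpha$ is smooth and nonzero away from the origin, so $\phi=\psi*u_+^\alpha$ for a Schwartz function $\psi$. Hence
$$\Pi=\int_0^\infty\psi(\lambda-\mu)\,\mu^\alpha S_\mu^\alpha\,d\mu .$$
For $|\mu-\lambda|\le R$ we have $F\subset\sqrt\mu\,\mathcal O$. The other values of $\mu$ contribute $O(1)$ by (6). So the hypothesis gives
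$$\|1_F\Pi1_F\|_{p\to p}\lesssim\lambda^\alpha. \tag{13}$$

**Step 2: the orbits.** Put $v=\sqrt{1-y_1^2}\,e_2$ and
$$\mathcal N=-\frac{|v|}{y_1}\begin{pmatrix}0&1&0\\1&0&1\\0&-1&0\end{pmatrix}\oplus0_{d-3},\qquad\mathcal A(t)=\mathcal N\cos t+\mathrm{Id}\,\sin t .$$
Then $\mathcal N^3=0$ and $\mathcal Ny=\mathcal N^{\mathsf T}y=-v$. Thus for $0<t\le1$,
$$\det\mathcal A(t)=\sin^dt,\qquad\|\mathcal A(t)^{-1}\|\lesssim t^{-3}.$$
The curve $z(t)=y\cos t+v\sin t$ satisfies $z'(t)=-\mathcal A(t)y$.

Let $L=R^{1/2}$ and $r=L^{-1/3}=\lambda^{-1/12}$. For $u\in\mathbb Z^d$ with $u_1=0$ and $|u|\le L$, consider the orbit
$$z_u(t)=Rz(t)+\mathcal A(t)u.$$
Because $\mathcal N^{\mathsf T}y=-v$, its energy is $|z_u(0)|^2+|z_u'(0)|^2=\lambda+O(R)$. For $|t-t'|\lesssim1/L$, Taylor's formula gives
$$z_u(t)=Rz(t')+\mathcal A(t')\big(u-R(t-t')y\big)+O(1). \tag{14}$$

**Step 3: wave packets.** Let $\varphi_u(x)=\pi^{-d/4}e^{iz_u'(0)\cdot x-|x-z_u(0)|^2/2}$. The standard formulas for coherent states are
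$$|V(t)\varphi_u(x)|=\pi^{-d/4}e^{-|x-z_u(t)|^2/2},\qquad\|\Pi\varphi_u\|_2^2=e^{-m}m^n/n!,$$
where $m=n+O(\sqrt n)$ is half the energy. By Stirling's formula, $\|\Pi\varphi_u\|_2^2\sim1/R$.

Let $I=[\eta/4,\eta/2]$ and $J=[r,2r]$, and define
$$f_u=\int_IV(t)\varphi_u\,dt,\qquad g_u=\int_JV(t)\varphi_u\,dt .$$
Since $\Pi V(t)=\Pi$, we have $\langle\Pi f_u,g_u\rangle\sim r/R$. Since $|z_u(t)-z_u(t')|\gtrsim R|t-t'|$ on $[0,1]$, we have $|f_u|,|g_u|\lesssim1/R$.

Let $K=\lambda^\varepsilon$ with $\varepsilon$ small. Truncate $f_u$ and $g_u$ to the $K$-neighbourhoods $F_u$ of $z_u(I)$ and $G_u$ of $z_u(J)$, respectively. These sets lie in $F$. The truncation errors in $L^2$ are smaller than any negative power of $\lambda$, so still $\operatorname{Re}\langle\Pi f_u,g_u\rangle\gtrsim r/R$.

**Step 4: the geometry.** Put $\mathcal V=RL^{d-1}=L^{d+1}$.

Suppose $F_u\cap F_{u'}\neq\emptyset$. Then $|z_u(t)-z_{u'}(t')|\le2K$ for some $t,t'\in I$, which forces $|t-t'|\lesssim1/L$. By (14), $u-u'-R(t-t')y=O(K)$. Since $u-u'\perp y$, we get $|u-u'|\lesssim K$. So the sets $F_u$ have overlap $O(K^{d-1})$, and
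$$\Big\|\Big(\sum_u|f_u|^2\Big)^{1/2}\Big\|_p\lesssim K^CR^{-1}\mathcal V^{1/p}.$$

The sets $G_u$, by contrast, are compressed. Split $J$ into $O(rL)$ intervals of length at most $1/L$, and choose a point $t'$ in each. We have $\|\mathcal A(t')^{-1}\|\lesssim r^{-3}=L$. So by (14), the corresponding part of $\bigcup_uG_u$ lies in $Rz(t')+\mathcal A(t')B(0,CKL)$, a set of volume $O((KLr)^d)$. Hence $|\bigcup_uG_u|\lesssim K^d\mathcal Vr^{d+1}$. Also $\sum_u\|g_u\|_2^2\lesssim K^CR^{-2}\mathcal Vr$. By Hölder's inequality,
$$\Big\|\Big(\sum_u|g_u|^2\Big)^{1/2}\Big\|_{p'}\lesssim K^C(\mathcal Vr^{d+1})^\vartheta R^{-1}(\mathcal Vr)^{1/2}.$$

**Step 5: conclusion.** Take independent random signs $\epsilon_u$. By (13), Hölder's inequality and Khintchine's inequality,
$$\frac{\mathcal Vr}{R^2}\lesssim\Big|\mathbb E\Big\langle\Pi\sum_u\epsilon_uf_u,\ \sum_u\epsilon_ug_u\Big\rangle\Big|\lesssim\lambda^\alpha K^C\,\frac{\mathcal V}{R^2}\,r^{(d+1)\vartheta+1/2}.$$
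Since $(d+1)\vartheta-\frac12=3\gamma(p)$, this says $\lambda^{\alpha+C\varepsilon}\gtrsim r^{-3\gamma(p)}=\lambda^{\gamma(p)/4}$. Letting $\lambda\to\infty$ and then $\varepsilon\to0$ gives $\alpha\ge\gamma(p)/4$. ∎

## References

[B] J. Bourgain, $L^p$-estimates for oscillatory integrals in several variables, *Geom. Funct. Anal.* 1 (1991).

[CS] L. Carleson, P. Sjölin, Oscillatory integrals and a multiplier problem for the disc, *Studia Math.* 44 (1972).

[F] C. Fefferman, The multiplier problem for the ball, *Ann. of Math.* 94 (1971).

[GHI] L. Guth, J. Hickman, M. Iliopoulou, Sharp estimates for oscillatory integral operators via polynomial partitioning, *Acta Math.* 223 (2019); arXiv:1710.10349.

[H] L. Hörmander, Oscillatory integrals and multipliers on $FL^p$, *Ark. Mat.* 11 (1973).

[K] G. E. Karadzhov, Riesz summability of multiple Hermite series in $L^p$ spaces, *C. R. Acad. Bulgare Sci.* 47 (1994).

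[KT] H. Koch, D. Tataru, $L^p$ eigenfunction bounds for the Hermite operator, *Duke Math. J.* 128 (2005).

[LR] S. Lee, J. Ryu, Bochner–Riesz means for the Hermite and special Hermite expansions, *Adv. Math.* 400 (2022); arXiv:2104.09826.

[O] OpenAI, manuscript (2026) on the local smoothing conjecture in every dimension, which implies the restriction conjecture. See the account in *Restriction estimates using multilinear Kakeya*, arXiv:2610.17752.

[R] K. M. Rogers, A local smoothing estimate for the Schrödinger equation, *Adv. Math.* 219 (2008).

[Sc] R. Schippa, Local smoothing for the Hermite wave equation, arXiv:2403.19108.

[So] C. D. Sogge, Concerning Nikodym-type sets in 3-dimensional curved spaces, *J. Amer. Math. Soc.* 12 (1999).

[T1] S. Thangavelu, *Lectures on Hermite and Laguerre Expansions*, Princeton University Press, 1993.

[T2] S. Thangavelu, Hermite and special Hermite expansions revisited, *Duke Math. J.* 94 (1998).

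[Z] A. Zygmund, On Fourier coefficients and transforms of functions of two variables, *Studia Math.* 50 (1974).
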